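\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Zero sets are not described by their size]{Zero sets of Hardy and Bergman functions in several variables are not described by their size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

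\begin{abstract}
Henkin and Skoda described the zero sets of the Nevanlinna class in the unit ball of $\mathbb{C}^n$ by a bound on their size, the Blaschke condition. It is an old problem to find similar descriptions for the Hardy and Bergman spaces of the ball, and for the Nevanlinna class of the polydisk. We show that none exist when $n\geq 2$. Given any Hardy-Orlicz class in the ball which is smaller than the Nevanlinna class, we find a bounded holomorphic function whose zero set has exactly two irreducible components, both smooth, neither of which is the zero set of a function in the class. In the polydisk we do the same for the Nevanlinna class itself. In both domains the components also admit no defining function of growth $\exp(C\operatorname{dist}(z,\partial\Omega)^{-\alpha})$ with $\alpha<1$. In particular, Horowitz's theorem on subsets of Bergman zero sets fails in several variables even if an arbitrary loss in the exponent and in the standard weight is allowed. In the ball, we show that the growth with $\alpha=1$ always suffices.
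\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $n\geq 2$, and let $\Omega$ be the unit ball $\B$ or the unit polydisk $\D^n$ in $\mathbb{C}^n$. We write $\|z\|$ for the norm whose unit ball is $\Omega$, and $\sigma$ for the normalized measure on the sphere $\Sp$ or on the torus. The zero set of a function $G$ in the space $\Hol(\Omega)$ of holomorphic functions is denoted by $Z(G)$. The same set with multiplicities is the \textit{divisor} of $G$.

In the unit disk, the zero sets of the Hardy spaces and of the Nevanlinna class are described by the Blaschke condition, and those of functions of polynomial growth by a condition of Korenblum \cite{Kor75}. In the ball, the Henkin-Skoda theorem \cite{Hen75,Sko76} says that $X$ is the divisor of a Nevanlinna function if and only if $1-|z|$ is integrable against the area measure of $X$. All these conditions ask that there be not too many zeros. We will use only one feature of them.

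\begin{defn}[\textbf{Size condition}]
A property of divisors is a \textit{size condition} if, whenever it holds for $X$, it holds also for every divisor $Y$ with $0\leq Y\leq X$.
\end{defn}

Any collection of upper bounds on integrals of positive forms over $X$ is a size condition, however the forms are weighted or localized. Conditions of Blaschke, Carleson and Korenblum type are all of this kind.

We consider three types of function classes. The Nevanlinna class $N(\Omega)$ is defined by $\sup_{t<1}\int\log^+|G(t\eta)|\,d\sigma(\eta)<\infty$. For a continuous increasing function $\varphi:[0,\infty)\to[0,\infty)$ satisfying
\begin{equation}\label{E:Super}
\lim_{x\to\infty}\varphi(x)/x=\infty,
\end{equation}
the Hardy-Orlicz class $H_\varphi(\B)$ is defined by
\[ \sup_{t<1}\int_{\Sp}\varphi\big(\log^+|G(t\eta)|\big)\,d\sigma(\eta)<\infty. \]
Already for $\varphi(x)=x^2$ it contains all the Hardy spaces $H^p$, $p>0$. If $\varphi$ is convex and unbounded, and \eqref{E:Super} fails, then $H_\varphi=N$. Finally, $\E(\Omega)$ consists of the functions which satisfy
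\begin{equation}\label{E:Growth}
\log|G(z)|\leq \frac{K}{(1-\|z\|)^{\alpha}},\quad z\in\Omega,
\end{equation}
for some $K$ and some $\alpha\in(0,1)$. It contains all functions of polynomial growth, and so all Bergman spaces with standard weights.

\begin{thm}\label{T:Ball}
Let $\varphi$ satisfy \eqref{E:Super}. There exists a bounded holomorphic function in $\B$ whose zero set is the union of two connected smooth hypersurfaces, neither of which is the zero set of a function in $H_\varphi(\B)\cup\E(\B)$.
\end{thm}

\begin{thm}\label{T:Poly}
There exists a bounded holomorphic function in $\D^n$ whose zero set is the union of two connected smooth hypersurfaces, neither of which is the zero set of a function in $N(\D^n)\cup\E(\D^n)$.
\end{thm}

In both statements, the functions which are ruled out may vanish to any order on the hypersurface. The following consequence is immediate.

\begin{cor}\label{C:NoSize}
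Let $\mathcal{X}$ be a class of holomorphic functions which contains the bounded ones, and which is contained in $H_\varphi(\B)\cup\E(\B)$ or in $N(\D^n)\cup\E(\D^n)$. Then no size condition characterizes the divisors of functions in $\mathcal{X}$.
\end{cor}

So among the Hardy-Orlicz classes of the ball given by convex unbounded $\varphi$, the Nevanlinna class is the only one for which a theorem of Henkin-Skoda type exists. In the polydisk there is no such theorem even for the Nevanlinna class.

\subsection{What was known}
Rudin showed that the zero sets of $H^p(\B)$ depend on $p$, and proved a similar result for Hardy-Orlicz classes (see \cite[Section 7.3]{Rud80}). This excludes a single description for all the classes, but leaves room for a size condition for each of them. Varopoulos took up the question in \cite{Var80}, and proved that a Carleson-type size condition is sufficient for $X$ to be the divisor of a function in $\bigcup_{p>0}H^p$. His theorem has been extended to other domains in \cite{Ale16,CD18}. A geometric characterization of $H^p$ zero sets is requested in \cite[Problem 5.6.2]{BFGK95}. For growth classes in the ball, Bruna and Massaneda \cite{BM95} found sufficient conditions which generalize those of Korenblum.

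In the bidisk, there are geometric characterizations for classes defined by volume integrals of $\log|G|$, due to Charpentier \cite{Cha84}, Andersson \cite{And85} and Ortega-Cerd\`a \cite{OC98}. For the Nevanlinna class and for bounded functions, sufficient conditions appear in \cite{Rud69,Zar74,CO96}.

Two positive results concern parts of zero sets directly. Horowitz \cite{Hor74} proved that in the disk every subset of a zero set of the Bergman space $A^p$ is again a zero set of $A^p$. (See \cite{ACP26} for spaces in the disk which behave differently.) In two variables, Taylor \cite{Tay75} answered a question of Alexander as follows.

\begin{thm*}[\textbf{Taylor}]
If $f$ is holomorphic near the closed ball or the closed bidisk in $\mathbb{C}^2$, then every irreducible component of its zero set in the open domain is the zero set of a bounded holomorphic function.
\end{thm*}

Our theorems show how much is lost when $f$ is merely bounded.

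For one fixed Hardy space there is an elementary example, presumably known to specialists. By \cite{Hor74}, for large $k$ there is a function $G$ in the disk with $|G(\lambda)|\leq(1-|\lambda|^2)^{-k/2}$ whose zeros do not form an $A^p$ zero set. Then $z_1^kG(z_2)$ is bounded in the ball of $\mathbb{C}^2$, and restriction to the disk $z_1=0$ shows that $\{G(z_2)=0\}$ is not an $H^p$ zero set. It is, however, an $H^q$ zero set for small $q$. So the example says nothing about Varopoulos' class $\bigcup_p H^p$, about Korenblum's class, or about the larger classes treated here.

Corollary~\ref{C:NoSize} settles the characterization problem for size conditions, in the negative. It does not exclude a description of some other kind, and we do not offer one. Any such description has to allow for an admissible divisor to become inadmissible when a component is removed.

\subsection{The technique: generic factorizations}
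We consider all pairs $(g,\tilde g)$ of holomorphic functions with $|g\tilde g|\leq1$, and show that the product of a generic pair has the required properties. Baire's theorem reduces this to the construction of pairs $(P,Q)$ close to $(1,1)$ for which $Pe^E$ is large for every holomorphic $E$ with $E(0)=0$.

We first construct a local model, in which the unavoidable size of one factor is much larger than the size of the product. Then we move the model to a small distance $\delta$ from the boundary. There it is seen from the origin with harmonic measure of order $\delta$, so we can afford to give it a multiplicity of order $1/\delta$. This accounts for the exponent $1$ in \eqref{E:Growth}.

In the ball the model is a pair of explicit polynomials. To reach all Hardy-Orlicz classes we use many copies of it, with multiplicities prescribed by an inner function. In the polydisk a different model is needed. It is a plurisubharmonic function whose Levi form dominates that of a function lying far from the pluriharmonic ones in $L^1(\T^2)$.

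\subsection{A complement: sharpness in the ball}
By the Henkin-Skoda theorem, the condition \eqref{E:Super} cannot be removed from Theorem~\ref{T:Ball}. The restriction $\alpha<1$ cannot be removed either.

\begin{thm}\label{T:Sharp}
Let $f\not\equiv0$ be bounded and holomorphic in $\B$. Every divisor which is dominated by the divisor of $f$ is the divisor of a function $G$ satisfying $\log|G(z)|\leq C/(1-|z|)$ for some $C>0$.
\end{thm}

\subsection{Outline of the note}
In Section~\ref{S:Generic} we reduce Theorems~\ref{T:Ball} and \ref{T:Poly} to Proposition~\ref{P:Avoid}. Section~\ref{S:Disk} contains an estimate in one variable. The proposition is proved for the ball in Section~\ref{S:Ball}, and for the polydisk in Section~\ref{S:Poly}. Section~\ref{S:Sharp} contains the proof of Theorem~\ref{T:Sharp}.

\section{Generic factorizations of bounded functions}\label{S:Generic}

\subsection{The space of pairs}
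Let
\[ \Pa:=\big\{(g,\tilde g)\in\Hol(\Omega)^2: |g\tilde g|\leq 1 \text{ in }\Omega,\ g(0)\tilde g(0)\neq0\big\}, \]
with the topology of locally uniform convergence. This is an open subset of a complete metric space, and so a Baire space. A property holds for a \textit{generic} pair if it holds on a countable intersection of dense open subsets of $\Pa$. Note that $\Pa$ is closed under componentwise multiplication, and that interchanging the two components is a homeomorphism of $\Pa$.

We call $(g,\tilde g)\in\Pa$ a \textit{polynomial pair} if both functions are polynomials, $|g\tilde g|<1$ on $\overline\Omega$, and $g$ is irreducible of degree at least $3$. Such pairs are dense. Indeed, we may dilate a given pair, multiply it by a constant slightly less than $1$, truncate the Taylor series, and use that for $n\geq2$ the irreducible polynomials of degree $d$ are dense among the polynomials of degree at most $d$.

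\subsection{Irreducibility}
We will use that the Milnor fiber of a reduced germ is connected \cite{KM75}. Precisely, let $G$ be holomorphic near $x\in\mathbb{C}^n$, $n\geq 2$, vanish at $x$, and have no repeated factors there. Then for every sufficiently small ball $B$ centered at $x$, the set $B\cap\{G=c\}$ is non-empty and connected for all sufficiently small $c\neq0$.

\begin{lem}\label{L:Irred}
For a generic pair, $dg\neq0$ on $Z(g)$, and $Z(g)$ is connected or empty.
\end{lem}

\begin{proof}
For $0<r<1$, let $\Pa_r$ be the set of pairs for which $Z(g)\cap r\overline\Omega$ is empty or lies in a single component of the manifold $\{g=0,\ dg\neq0\}$. It suffices to show that $\Pa_r$ is open and dense.

Let $(g,\tilde g)\in\Pa_r$. The compact set $Z(g)\cap r\overline\Omega$ lies in a connected, relatively compact open subset $V$ of that manifold. If $g_1$ is close to $g$, then by the implicit function theorem the zeros of $g_1$ in a thin tube over $V$ form a graph over $V$, on which $dg_1\neq0$. Outside of the tube, $g_1$ has no zeros in $r\overline\Omega$. So $\Pa_r$ is open.

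For the density we need some polynomials $p$ with $|p|<1$ in $\Omega$. In the polydisk we use $p(z)=\bar\zeta z_j$, where $\zeta\in\T$. In the ball we use $p(z)=\ip{z}{a}^2+\ip{z}{b}^2$, where $a,b$ are orthonormal. The set $\Gamma_p:=\overline\Omega\cap\{p=1\}$ is connected: it is $\overline\Omega\cap\{z_j=\zeta\}$ in the first case, and the circle $\{a\cos\theta+b\sin\theta\}$ in the second.

Any two boundary points lie in a connected finite union of sets $\Gamma_p$. In the polydisk this holds since sets belonging to different indices $j$ intersect. In the ball, two unit vectors with a real inner product lie on a common circle $\Gamma_p$. Given $\zeta,\eta\in\Sp$, choose a unit vector $\xi\perp\zeta$ and a number $\theta$ for which $\ip{e^{i\theta}\zeta}{\eta}$ is real. Then consecutive terms of the sequence $\zeta,\xi,e^{i\theta}\zeta,\eta$ have real inner products.

Now let $(g,\tilde g)$ be a polynomial pair. We may assume that $g$ has zeros in $\overline\Omega$. They form a semialgebraic set, which has finitely many components. Each component meets $\partial\Omega$, since $\Omega$ contains no compact hypersurface. We can thus choose distinct $p_1,\dots,p_l$ as above so that the zero set in $\overline\Omega$ of
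\[ G:=g\prod_{i=1}^l\frac{t(1-p_i)}{1-tp_i},\qquad 0<t<1, \]
is connected. Each factor of the product has modulus at most $2t/(1+t)<1$ on $\overline\Omega$, and tends to $1$ locally uniformly in $\Omega$ as $t\to1$. Fix $t$ close to $1$. The polynomials $g,1-p_1,\dots,1-p_l$ are irreducible and pairwise non-proportional, so the germs of $G$ have no repeated factors. Choose $\rho\in(1,1/r)$ close to $1$, so that $G$ is holomorphic and $|G\tilde g|<1$ near $\rho\overline\Omega$.

Cover $\overline\Omega\cap\{G=0\}$ by finitely many balls $B_i\subset\rho\Omega$, centered on this set, which have the property stated before the lemma. Since the set is connected, any two of the balls are joined by a chain in which consecutive balls have a common zero of $G$. By the open mapping theorem, for small $c$ such consecutive balls also have a common point of $\{G=c\}$. Hence for small $c\neq 0$ the set $\{G=c\}\cap\bigcup_iB_i$ is connected, and by compactness it contains $\{G=c\}\cap\overline\Omega$. If $c$ is moreover a regular value, then $\big(G(\rho z)-c,\ \tilde g(\rho z)\big)$ belongs to $\Pa_r$. This pair can be made as close to $(g,\tilde g)$ as we wish.
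\end{proof}

\subsection{Avoidable families}
By an \textit{associate} of $P\in\Hol(\Omega)$ we mean a function $Pe^E$, where $E\in\Hol(\Omega)$ and $E(0)=0$.

\begin{defn}
A family $\K\subset\Hol(\Omega)$ is \textit{avoidable} if every neighbourhood of $(1,1)$ in $\Pa$ contains a pair $(P,Q)$ such that no associate of $P$ belongs to $\K$.
\end{defn}

\begin{prop}\label{P:Avoid}
A family $\K\subset\Hol(\Omega)$ is avoidable in each of the following cases.
\begin{enumerate}[(i)]
\item All $G\in\K$ satisfy \eqref{E:Growth} with the same $K$ and the same $\alpha\in(0,1)$.
\item $\Omega=\B$, and the functions $\eta\mapsto\log^+|G(t\eta)|$, $G\in\K$, $0<t<1$, are uniformly integrable on $\Sp$.
\item $\Omega=\D^n$, and the functions $\eta\mapsto\log^+|G(t\eta)|$, $G\in\K$, $0<t<1$, are bounded in $L^1(\T^n)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems~\ref{T:Ball} and \ref{T:Poly}, assuming the proposition]
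We first check that the three types of families are preserved under division by a polynomial $g$ with $g(0)\neq0$. If $\|\eta\|=1$, then $g(\lambda\eta)=g(0)\prod_i(1-c_i\lambda)$, with at most $\deg g$ factors. Since $|1-xe^{i\theta}|\geq|\sin\theta|$ for real $x$, we get
\begin{equation}\label{E:Division}
\sup_{\|\eta\|=1,\ t<1}\int_0^{2\pi}\Big(\log^+\frac1{|g(te^{i\theta}\eta)|}\Big)^p d\theta<\infty,\qquad 1\leq p<\infty.
\end{equation}
Put $\K/g:=\{G\in\Hol(\Omega):gG\in\K\}$. By \eqref{E:Division} with $p=2$, if $\K$ is of type (ii) or (iii), then so is $\K/g$. If $\K$ is of type (i), we estimate $\log|G(\lambda\eta)|$ by its Poisson integral over the circle of radius $(1+|\lambda|)/2$. H\"older's inequality and \eqref{E:Division} with $p=1/\alpha$ then show that $\K/g$ is of type (i).

Let $\K$ be a compact family of one of the three types, and let $\mathcal{F}(\K)$ be the set of pairs $(g,\tilde g)\in\Pa$ for which $g$ has an associate in $\K$. This set is closed. Indeed, suppose that $g_j\to g$, $g(0)\neq0$, and $G_j=g_je^{E_j}\in\K$. The functions $\log|G_j|$ and $\log|g_j|$ are locally uniformly bounded above, and bounded below at the origin. So they are bounded in $L^1_{loc}$, and so are their differences $\Re E_j$. A subsequence of $(E_j)_j$ therefore converges to some $E$, and $ge^E\in\K$.

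The set $\mathcal{F}(\K)$ has no interior. For if $(g,\tilde g)$ is a polynomial pair, then the proposition applied to $\K/g$ gives pairs $(gP,\tilde gQ)$ outside of $\mathcal{F}(\K)$ and arbitrarily close to $(g,\tilde g)$.

We apply this to the compact families defined, for $l=2,3,\dots$, by
\[ \log|G(z)|\leq l(1-\|z\|)^{-1+1/l}, \]
and by
\[ \sup_{t<1}\int_\Sp\varphi\big(\log^+|G(t\eta)/l|\big)d\sigma\leq l\quad\text{or}\quad \sup_{t<1}\int_{\T^n}\log^+|G(t\eta)|\,d\sigma\leq l, \]
according to the domain. The families involving $\varphi$ are of type (ii) because of \eqref{E:Super}. By Baire's theorem and symmetry, there is a pair $(g,\tilde g)$ such that both functions satisfy the conclusion of Lemma~\ref{L:Irred}, and neither has an associate in any of these families. In particular, both have zeros.

Suppose that $Z(G)=Z(g)$ for a function $G$ in one of the classes named in the theorems. Since $Z(g)$ is connected and $dg\neq0$ on it, we have $G=g^me^E$ for some integer $m\geq1$ and some $E\in\Hol(\Omega)$. The associate $ge^{(E-E(0))/m}$ of $g$ has modulus equal to a constant multiple of $|G|^{1/m}$, and so it belongs to one of our families. This is a contradiction. The same applies to $\tilde g$, and $f=g\tilde g$ is the desired function.
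\end{proof}

\section{A lower estimate in the disk}\label{S:Disk}

For $0\leq r<1$, let $\Delta(r):=\{\lambda:|\lambda-r|\leq\frac12|1-r\lambda|\}$. Part (b) below is a version for subharmonic functions of a classical theorem of Cartwright \cite{Car33}. We include the short proof, which follows the usual route through a subdomain tangent to the circle.

\begin{lem}\label{L:Disk}
Let $V$ be subharmonic in $\D$, with $V(0)\geq-K$ for some $K\geq0$.
\begin{enumerate}[(a)]
\item If $V\leq0$, then $\max_{\Delta(r)}V\geq-K/(1-r)$.
\item If $V(\lambda)\leq K(1-|\lambda|)^{-\alpha}$ with $0<\alpha<1$, then $\max_{\Delta(r)}V\geq-C_\alpha K/(1-r)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $r\leq1/2$, then $0\in\Delta(r)$. Otherwise, the harmonic measure at $0$ of $\partial\Delta(r)$ in the domain $\D\setminus\Delta(r)$ equals $\log(1/r)/\log2\geq1-r$. Hence $V(0)\leq(1-r)\max_{\Delta(r)}V$.

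(b) We regard $V$ as a function of $\zeta=(1+\lambda)/(1-\lambda)$ in the right half-plane, where $(1-|\lambda|)^{-1}\leq|1+\zeta|^2/\Re\zeta$. Choose $\gamma\in(0,1)$ with $\beta:=\alpha(2-\gamma)<1$, and put
\[ \omega(\zeta)=\frac\zeta2+\frac12\Big(\frac{1+\zeta}2\Big)^\gamma . \]
Then $\omega(1)=1$, $|1+\omega(\zeta)|\leq2|1+\zeta|$ and $\Re\omega(\zeta)\geq c_\alpha|1+\zeta|^\gamma$. So for a suitable constant $C$, the subharmonic function
\[ V_1(\zeta):=V(\omega(\zeta))-CK\Re(1+\zeta)^\beta \]
is non-positive, and $V_1(1)\geq-(1+2C)K$. Take $x\geq1$ with $\omega(x)=(1+r)/(1-r)$, and note that $x\leq4/(1-r)$. By (a), there is a point $\zeta$ within pseudohyperbolic distance $1/2$ of $x$ at which $V_1(\zeta)\geq-(1+2C)Kx$. By the Schwarz-Pick lemma, $\omega(\zeta)$ corresponds to a point of $\Delta(r)$. Since $V(\omega(\zeta))\geq V_1(\zeta)$, we are done.
\end{proof}

\section{The construction in the ball}\label{S:Ball}

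In this section, the constants $c$ and $C$ depend only on $n$, unless a subscript indicates otherwise.

\subsection{A local model}
Put $s=n+3$. For a large integer $M$, let
\[ p(w)=1+M(1+w_1)^sw_2^{M^2},\qquad q(w)=1-(1+w_1)^s. \]
In $\B$ we have $|q(w)|\leq C|w_1|$ and $|w_1||w_2|^{M^2}\leq1/M$. Therefore
\begin{equation}\label{E:Model}
|p(w)q(w)|\leq1+C|1+w_1|^s,\quad w\in\B,
\end{equation}
with a constant which does not depend on $M$.

Let $0<\delta<1/2$, $r=1-\delta$, and $a=r\zeta$ with $\zeta\in\Sp$. If $\zeta=e_1$, we define an automorphism of $\B$ by
\[ \Phi_a(z)=\Big(\frac{z_1-r}{1-rz_1},\ \frac{\sqrt{1-r^2}\,(z_2,\dots,z_n)}{1-rz_1}\Big). \]
For other $\zeta$, we first apply a unitary map which takes $\zeta$ to $e_1$. Then $\Phi_a(a)=0$, and $w=\Phi_a(z)$ satisfies
\begin{equation}\label{E:Coord}
|1+w_1|\leq\frac{2\delta}{|1-\ip za|},\qquad\text{and}\qquad |w_2|^2\leq\frac23\ \text{ if }|z|\leq\sqrt r.
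\end{equation}
To see the second inequality, take $\zeta=e_1$ and write $|z_1|=y\sqrt r$. Then
\[ |w_2|^2\leq\frac{r(1-r^2)(1-y^2)}{(1-r^{3/2}y)^2}\leq\frac{r(1-r^2)}{1-r^3}\leq\frac23. \]

We call points $\zeta_j\in\Sp$ \textit{$\delta$-separated} if $|1-\ip{\zeta_i}{\zeta_j}|\geq\delta$ for $i\neq j$. Recall that $|1-\ip zw|^{1/2}$ satisfies the triangle inequality in $\overline\B$, and that the cap $\{\eta\in\Sp:|1-\ip\eta\zeta|<\delta\}$ of radius $\delta$ has measure comparable to $\delta^n$ \cite[Section 5.1]{Rud80}. The caps of radius $\delta/4$ around $\delta$-separated points are disjoint. So there are at most $C\delta^{-n}$ such points, and by \cite[Proposition 1.4.10]{Rud80} the points $a_j=r\zeta_j$ satisfy
\begin{equation}\label{E:Sum}
\sum_j\frac{\delta^{n+1}}{|1-\ip z{a_j}|^{n+1}}\leq C\delta\int_\Sp\frac{d\sigma(\eta)}{|1-\ip{rz}\eta|^{n+1}}\leq C,\quad z\in\B.
\end{equation}

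\begin{lem}\label{L:Sampling}
Let $0<\rho<1$, and let the points $\zeta_j$, $j\in J$, be $\delta$-separated. There is a set $A\subset\Sp$ with $\sigma(A)\leq C_\rho\delta^n\#J$ such that every continuous plurisubharmonic function $v\geq0$ in $\B$ satisfies
\[ \delta^n\sum_{j\in J}\max_{|w|\leq\rho}v\big(\Phi_{a_j}^{-1}(w)\big)\leq C_\rho\sup_{t<1}\int_Av(t\eta)\,d\sigma(\eta). \]
\end{lem}

\begin{proof}
By subharmonicity, the $j$-th maximum is at most $C_\rho$ times the integral of $v\circ\Phi_{a_j}^{-1}$ over the ball $|w|<(1+\rho)/2$. The image of this ball under $\Phi_{a_j}^{-1}$ consists of points $t\eta$ with $1-t\leq C_\rho\delta$ and $\eta\in A_j$, where $A_j$ is the cap of radius $C_\rho\delta$ around $\zeta_j$. The real Jacobian of $\Phi_{a_j}$ is at most $(2/\delta)^{n+1}$. By separation, no point lies in more than $C_\rho$ of the caps $A_j$. We let $A$ be their union, change variables, and integrate in polar coordinates.
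\end{proof}

\subsection{Copies of the model near the boundary}
Let $F_0\in\Hol(\B)$ have positive real part, with $F_0(0)=1$. For $0<\epsilon<1$, put $F=\epsilon F_0$ and $H=\Re F$. Harnack's inequality, in its invariant form, reads
\begin{equation}\label{E:Harnack}
H(a)\leq\frac{4|1-\ip ab|^2}{(1-|a|^2)(1-|b|^2)}H(b),\quad a,b\in\B.
\end{equation}
Given $\delta$-separated points $\zeta_j$, we set $m_j=\lfloor H(a_j)\rfloor$ and $w^j=\Phi_{a_j}(z)$. By \eqref{E:Harnack} with $b=rz$, we have $m_j\leq16\delta^{-2}|1-\ip z{a_j}|^2H(rz)$. Together with \eqref{E:Coord} and \eqref{E:Sum}, this gives
\begin{equation}\label{E:Majorant}
\sum_jm_j|1+w_1^j|^s\leq CH(rz),\quad z\in\B.
\end{equation}
By \eqref{E:Model} and \eqref{E:Majorant}, there is a constant $C_0=C_0(n)$ for which the functions
\[ P(z):=\prod_jp(w^j)^{m_j},\qquad Q(z):=e^{-C_0F(rz)}\prod_jq(w^j)^{m_j} \]
satisfy $|PQ|\leq1$.

On a fixed compact subset of $\B$, the left-hand side of \eqref{E:Majorant} is $O(\delta^2)$. Indeed, there are $O(\delta^{-n})$ terms, $m_j=O(1/\delta)$, and $|1+w_1^j|=O(\delta)$. So if $M$ is fixed and $\delta\to0$, then $(P,Q)\to(1,e^{-C_0\epsilon F_0})$. Given $F_0$ and a neighbourhood of $(1,1)$ in $\Pa$, \textit{we fix $\epsilon$ so that, for every $M$, the pair $(P,Q)$ lies in the neighbourhood when $\delta$ is small enough.}

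\begin{lem}\label{L:Obstruction}
Let $M$ be larger than a constant depending only on $n$, and let $\rho=2^{-1/M^2}$. Then
\begin{equation}\label{E:PSmall}
\big|\log|P(z)|\big|\leq H(rz),\quad|z|\leq\sqrt r.
\end{equation}
Let $G=Pe^E$ be an associate of $P$, and put $h=\Re E$. If $H(a_j)\geq1$, then
\begin{equation}\label{E:Obstruction}
\tfrac14H(a_j)\log M\leq S_j-h(a_j),\quad\text{where } S_j:=\max_{|w|\leq\rho}\log^+\big|G(\Phi_{a_j}^{-1}(w))\big|.
\end{equation}
\end{lem}

\begin{proof}
If $|z|\leq\sqrt r$, then $|p(w^j)-1|\leq M(2/3)^{M^2/2}|1+w_1^j|^s$ by \eqref{E:Coord}. So \eqref{E:PSmall} follows from \eqref{E:Majorant} when $M$ is large.

The function $\lambda\mapsto G(\Phi_{a_j}^{-1}(\lambda e_2))$ is divisible by $(1+M\lambda^{M^2})^{m_j}$. This polynomial equals $1$ at the origin, and has modulus at least $(M/3)^{m_j}$ on the circle $|\lambda|=\rho$. The maximum principle applied to the quotient gives
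\[ \log|P(a_j)|+h(a_j)=\log|G(a_j)|\leq S_j-m_j\log(M/3). \]
Here $m_j\geq H(a_j)/2$, while $\log|P(a_j)|\geq-36H(a_j)$ by \eqref{E:PSmall} and \eqref{E:Harnack}. This implies \eqref{E:Obstruction} for large $M$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:Avoid} in the ball}

\begin{proof}[Proof of part (i)]
Take $F_0=(1+z_1)/(1-z_1)$ and the single point $\zeta_1=e_1$, so that $H(a_1)\geq\epsilon/\delta$. Suppose that an associate $G$ of $P$ satisfies \eqref{E:Growth}. Then $S_1\leq C_MK\delta^{-\alpha}$.

On the disk $\{\lambda e_1\}$ we have $P\equiv1$. So $\lambda\mapsto h(\lambda e_1)$ is a harmonic function which vanishes at the origin and is at most $K(1-|\lambda|)^{-\alpha}$. By Lemma~\ref{L:Disk}, it is at least $-C_\alpha K/\delta$ at some point of $\Delta(r)$. It is at most $CK/\delta$ on the concentric pseudohyperbolic disk of radius $3/4$, and so Harnack's inequality gives $h(a_1)\geq-C_\alpha K/\delta$. For $\delta\leq\epsilon$, \eqref{E:Obstruction} now implies
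\[ \tfrac14\epsilon\log M\leq C_MK\delta^{1-\alpha}+C_\alpha K. \]
This is false if we first choose $M$ large, and then $\delta$ small.
\end{proof}

\begin{proof}[Proof of part (ii)]
By the theorem of Aleksandrov and L{\o}w \cite{Ale82,Low82}, there is a holomorphic function $I:\B\to\D$ with $I(0)=0$ whose radial limits have modulus $1$ almost everywhere. Take $F_0=(1+I)/(1-I)$. The radial limits of $1-I$ are non-zero almost everywhere, so
\begin{equation}\label{E:Singular}
\int_\Sp H(r\eta)\,d\sigma(\eta)=\epsilon,\qquad\lim_{r\to1}H(r\eta)=0\ \text{ for almost every }\eta.
\end{equation}
Let $(\zeta_j)_j$ be a maximal $\delta$-separated set. For a number $L\geq1$, put $J=\{j:H(a_j)\geq L\}$. The caps of radius $\delta$ around the points $\zeta_j$ cover $\Sp$, and $H(r\eta)\leq36H(a_j)$ on the $j$-th cap. Hence
\[ \epsilon\leq\int_\Sp\min\big(H(r\eta),36L\big)\,d\sigma(\eta)+C\delta^n\sum_{j\in J}H(a_j). \]
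By \eqref{E:Singular}, the integral tends to $0$ with $\delta$. So for $\delta$ small enough, depending on $L$, we have
\begin{equation}\label{E:MassJ}
\delta^n\sum_{j\in J}H(a_j)\geq c\epsilon.
\end{equation}
On the other hand, Lemma~\ref{L:Sampling} applied to $v=H$ and $\rho=1/2$ shows that $\delta^n\#J\leq C/L$.

Let $K\geq1$ bound the $L^1$-norms of the functions in (ii), and suppose that an associate $G$ of $P$ belongs to $\K$. Apply Lemma~\ref{L:Sampling} to $v=\log^+|G|$ and $\rho=2^{-1/M^2}$. The set $A$ has measure at most $C_M/L$. By uniform integrability, there is a choice of $L$, depending only on $M$ and $\K$, for which
\begin{equation}\label{E:SumS}
\delta^n\sum_{j\in J}S_j\leq1.
\end{equation}

By \eqref{E:PSmall}, we have $h(z)\leq\log^+|G(z)|+H(rz)$ for $|z|\leq\sqrt r$. Since $h(0)=0$, the means of $|h|$ over the spheres of radius at most $\sqrt r$ are bounded by $2(K+\epsilon)$. We apply Lemma~\ref{L:Sampling} once more, to $v(z)=|h(\sqrt rz)|$ and $\rho=1/2$, with $1-\sqrt r\in[\delta/2,\delta]$ in place of $\delta$. It gives
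\begin{equation}\label{E:Sumh}
\delta^n\sum_{j\in J}|h(a_j)|\leq CK,
\end{equation}
with a constant independent of $M$. Summing \eqref{E:Obstruction} over $J$, and using \eqref{E:MassJ}, \eqref{E:SumS} and \eqref{E:Sumh}, we obtain
\[ c\epsilon\log M\leq1+CK. \]
We choose $M$ so that this is false, then $L$ as in \eqref{E:SumS}, and finally a small $\delta$. No associate of the resulting $P$ belongs to $\K$.
\end{proof}

\section{The construction in the polydisk}\label{S:Poly}

Restriction to $z_3=\dots=z_n=0$ preserves the families of types (i) and (iii). Our pair $(P,Q)$ will depend only on $z_1$ and $z_2$, so we may assume that $n=2$. In this section, the constants $c$, $C$, $C_0$ and $C_1$ are absolute.

\subsection{A plurisubharmonic model}
Let $N$ be a large integer and $\tau=1-e^{-N}$. In the first variable we use the functions
\[ H(z_1)=\Re\frac{1+\tau z_1}{1-\tau z_1},\qquad A(z_1)=\frac1{\sqrt N}(1-\tau z_1)^{-1+i}. \]
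In the second variable we put $b_l(z_2)=z_2^{2^l}$ and
\[ \beta=\frac1N\sum_{l=1}^N|b_l|^2,\qquad B=\frac1{\sqrt N}\sum_{l=1}^Nb_l. \]
Choose $R=R(N)\in(1,2)$ so that $\tau R<1$, and so that $\log H\leq2N$ and $|b_l|\leq2$ in $R\D$ for $1\leq l\leq N$. For a constant $\kappa>0$, define in $R\D^2$ the smooth functions
\[ u=H\cdot\Big(\beta+\frac\kappa N\log H-4-2\kappa\Big),\qquad v_\pm=u\pm2\Re(A\overline B). \]

\begin{lem}\label{L:Psh}
There is an absolute constant $\kappa$ for which the following statements hold.
\begin{enumerate}[(a)]
\item The functions $v_\pm$ are plurisubharmonic in $R\D^2$, and $u\leq0$.
\item We have $|v_\pm|\leq C_0$ at the points of $R\D^2$ with $\Re z_1\leq0$.
\item There is a number $t=t(N)\in[7/8,1)$ such that every pluriharmonic function $h$ in $\D^2$ satisfies
\[ \int_{\T^2}|v_+(t\eta)+h(t\eta)|\,d\sigma(\eta)\geq c\sqrt N-C. \]
\end{enumerate}
\end{lem}

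\begin{proof}
The inequality $u\leq0$ is clear. For $z_2\neq0$, the ratios $|b_{l+1}'/b_l'|=2|z_2|^{2^l}$ are monotone in $l$, and at most three of them lie in $(1/2,3/2)$. Hence $\sum_l|b_l'|\leq C\max_l|b_l'|$. With $\gamma:=\partial\bar\partial\beta=N^{-1}\sum_l|b_l'|^2$, this gives
\[ |\bar\partial\beta|^2\leq C\gamma/N,\qquad|B'|^2\leq C\gamma. \]
Since $\partial H=\tau(1-\tau z_1)^{-2}$, we also have $|A'|^2\leq C|\partial H|^2/N$. The entries of the Levi matrix of $v_\pm$ are
\[ \partial_1\bar\partial_1v_\pm=\frac{\kappa|\partial H|^2}{NH},\qquad\partial_2\bar\partial_2v_\pm=H\gamma,\qquad\partial_1\bar\partial_2v_\pm=\partial H\,\bar\partial\beta\pm A'\overline{B'}. \]
The squared modulus of the last entry is at most $C\gamma|\partial H|^2/N$. So the matrix is positive semidefinite if $\kappa$ is a large enough absolute constant, and (a) follows.

If $\Re z_1\leq0$, then $|1-\tau z_1|\geq1$. Thus $0<H\leq1$ and $|A|\leq C/\sqrt N$, while $|B|\leq2\sqrt N$. This proves (b).

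For (c), we construct a test function. Write $(1-\lambda)^{-1+i}=\sum_ka_k\lambda^k$, where $a_k=\prod_{l=1}^k(1-i/l)$, so that $|a_k|\geq1$. For $k\geq1$, the $k$-th Taylor coefficient of $(1-\lambda)^i$ is $a_k-a_{k-1}=-ia_k/(k-i)$. The function $\psi_1(\lambda)=(1-\tau\lambda)^i-1$ is bounded by an absolute constant, vanishes at the origin, and satisfies
\[ \Im\int_\T A\overline{\psi_1}\,d\sigma=\frac1{\sqrt N}\sum_{k\geq1}\frac{k|a_k|^2}{k^2+1}\tau^{2k}\geq\frac1{2\sqrt N}\log\frac1{1-\tau^2}\geq c\sqrt N. \]

On $\T$ we have $\|B\|_2=1$ and $\|B\|_4^4\leq2$. Let $O$ be the outer function with $|O|=\min(1,3/|B|)$ on $\T$ and $O(0)>0$. Then
\[ \|1-O\|_2^2\leq2(1-O(0))\leq2\int_\T\log^+\frac{|B|}3\,d\sigma\leq\frac19. \]
So $\psi_2=BO$ is bounded by $3$, vanishes at the origin, and satisfies
\[ \Big|\int_\T\overline B\psi_2\,d\sigma\Big|\geq1-\|B\|_4^2\|1-O\|_2>\frac12. \]

The bounded function $\psi(\eta)=\overline{\psi_1(\eta_1)}\psi_2(\eta_2)$ has its Fourier spectrum in $\{(j,k):j<0<k\}$. It therefore annihilates $h(t\eta)$ for every pluriharmonic $h$, and it annihilates $\overline AB$. By the above, $|\int 2\Re(A\overline B)\psi\,d\sigma|\geq c\sqrt N$. The function $u=(v_++v_-)/2$ is plurisubharmonic and non-positive, so $\int|u|\,d\sigma\leq|u(0)|\leq C$. We conclude that $|\int v_+(t\eta)\psi(\eta)\,d\sigma|\geq c\sqrt N-C$ for $t=1$, and by continuity also for some $t\in[7/8,1)$, with a larger $C$. This implies (c).
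\end{proof}

\subsection{Passing to holomorphic functions}
We use H\"ormander's theorem \cite[Theorem 4.4.2]{Hor90} in the following form. If $W$ is plurisubharmonic in $R\D^2$, $R<2$, and $\theta$ is a $\bar\partial$-closed $(0,1)$-form, then $\bar\partial U=\theta$ has a solution with $\int|U|^2e^{-W}\leq C\int|\theta|^2e^{-W}$ whenever the right-hand side is finite.

\begin{lem}\label{L:Holo}
For every sufficiently large $m$, depending on $N$, there are functions $g_\pm\in\Hol(R\D^2)$ such that on $\overline{\D^2}$ we have
\begin{equation}\label{E:gpm}
\log|g_\pm|\leq m(v_\pm+C_1),\qquad\text{and}\qquad|g_\pm-1|\leq e^{-m}\ \text{ if }\Re z_1\leq-\tfrac34.
\end{equation}
Moreover, every pluriharmonic function $h$ in $\D^2$ satisfies
\begin{equation}\label{E:Far}
\int_{\T^2}\big|\log|g_+(t\eta)|+h(t\eta)\big|\,d\sigma(\eta)\geq(c\sqrt N-C)m.
\end{equation}
\end{lem}

\begin{proof}
Let $v$ be one of $v_\pm$. Put $L=24(C_0+1)$ and $W=v+L(\Re z_1+5/8)$. By Lemma~\ref{L:Psh}(b), we have $W\geq3$ if $-1/2\leq\Re z_1\leq0$, and $W\leq0$ if $\Re z_1\leq-2/3$. Fix a smooth function $\chi$ of $\Re z_1$, with values in $[0,1]$, which equals $1$ for $\Re z_1\leq-1/2$ and $0$ for $\Re z_1\geq0$. We solve $\bar\partial U=\bar\partial\chi$ with
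\[ \int_{R\D^2}|U|^2e^{-2mW}\leq C\int_{R\D^2}|\bar\partial\chi|^2e^{-2mW}\leq Ce^{-6m}, \]
and set $g=\chi-U$.

In the region $\Re z_1<-2/3$, the function $1-g=U$ is holomorphic and has $L^2$-norm at most $Ce^{-3m}$. This gives the second estimate in \eqref{E:gpm} for large $m$. We have $W\leq v+3L$ everywhere, and $v+3L\geq0$ on the support of $\chi$. Thus $\int|g|^2e^{-2m(v+3L)}\leq C$. The mean value inequality, on balls of a radius so small that $v$ oscillates by at most $1$ on them, gives $|g|\leq C_Ne^{m(v+3L+1)}$ on $\overline{\D^2}$. So for large $m$ the first estimate in \eqref{E:gpm} holds with $C_1=3L+2$.

Consider the non-negative function $D=m(v_++C_1)-\log|g_+|$, and take Poisson integrals over $t\T^2$ at the point $(-3/4,0)$. The Poisson integral of $v_+$ is non-positive, since $u\leq0$ and $B(0)=0$. That of $\log|g_+|$ is at least $\log|g_+(-3/4,0)|\geq-1$. The Poisson kernel is at least $1/13$, and hence $\int D(t\eta)\,d\sigma\leq Cm$. So $\log|g_+|$ is within $Cm$ of $mv_+$ in $L^1(t\T^2)$, and \eqref{E:Far} follows from Lemma~\ref{L:Psh}(c).
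\end{proof}

\subsection{Proof of Proposition~\ref{P:Avoid} in the polydisk}
For $0<\epsilon<1$, put
\[ r=1-\frac\epsilon m,\qquad w=\Phi(z)=\Big(\frac{z_1-r}{1-rz_1},z_2\Big), \]
and define
\[ P(z)=g_+(w),\qquad Q(z)=(1+e^{-m})^{-2}g_-(w)\exp\big(-8C_1m(1+w_1)\big). \]
Then $|PQ|\leq1$. If $\Re w_1\leq-3/4$, this follows from the second estimate in \eqref{E:gpm}. Otherwise it follows from $|g_+g_-|\leq e^{2C_1m}$. Since $m(1+w_1)=\epsilon(1+z_1)/(1-rz_1)$, we see that for fixed $N$
\[ (P,Q)\to\Big(1,\exp\Big(-8C_1\epsilon\frac{1+z_1}{1-z_1}\Big)\Big),\quad m\to\infty. \]
Given a neighbourhood of $(1,1)$ in $\Pa$, we fix $\epsilon$ so that, for every $N$, the pair $(P,Q)$ lies in it when $m$ is large enough.

Let $K\geq1$ be the constant in \eqref{E:Growth} in case (i), and a bound for the $L^1$-norms in case (iii). Suppose that an associate $G$ of $P$ belongs to $\K$, and note that $\log|G(0)|\geq-1$. The function $V=\log|G\circ\Phi^{-1}|$ is the sum of $\log|g_+|$ and a pluriharmonic function. We claim that there is a number $X$, independent of $N$, $m$ and $G$, such that for all sufficiently large $m$
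\begin{enumerate}[(a)]
\item $V$ has a separately harmonic majorant $Y\geq0$ on $t\overline{\D^2}$ with $Y(0)\leq Xm$,
\item $V(b,0)\geq-Xm$ for some $b$ with $|b|\leq1/2$.
\end{enumerate}

In case (i), we have $V\leq K\big(2m/(\epsilon(1-t))\big)^\alpha\leq m$ on $t\overline{\D^2}$ for large $m$, so we may take $Y\equiv m$. Statement (b) follows from Lemma~\ref{L:Disk}(b) applied to $\log|G(\cdot,0)|$.

In case (iii), the function $\log^+|G|$ has a separately harmonic majorant $Y_0$ in $\D^2$ with $Y_0(0)\leq K$ \cite[Chapter 3]{Rud69}. We take $Y=Y_0\circ\Phi^{-1}$. By Harnack's inequality, $Y(0)=Y_0(r,0)\leq2Km/\epsilon$. Statement (b) follows from Lemma~\ref{L:Disk}(a) applied to $\log|G(\cdot,0)|-Y_0(\cdot,0)$.

The Poisson kernel of $t\T^2$ at $(b,0)$ is bounded above and below by positive absolute constants. So the claim implies
\[ \int_{\T^2}|V(t\eta)|\,d\sigma\leq Y(0)+\int_{\T^2}(Y-V)(t\eta)\,d\sigma\leq Y(0)+C\big(Y(b,0)-V(b,0)\big)\leq CXm. \]
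Comparing with \eqref{E:Far}, we obtain $c\sqrt N\leq C+CX$. We choose $N$ so that this is false, and then a large $m$. No associate of the resulting $P$ belongs to $\K$. This completes the proof of Proposition~\ref{P:Avoid}, and with it the proofs of Theorems~\ref{T:Ball} and \ref{T:Poly}. \qed

\section{Sharpness of the growth exponent}\label{S:Sharp}

\subsection{Pluriharmonic approximations at each point}
Let $\nu$ be the normalized volume measure on $\B$. We use the estimate for the Poincar\'e-Lelong equation which underlies the Henkin-Skoda theorem (\cite{Hen75,Sko76}, see also \cite[Chapter 17]{Rud80}). It says that if $u$ is plurisubharmonic in $\B$ and the right-hand side below is finite, then there is a pluriharmonic function $h$ with
\begin{equation}\label{E:HS}
\int_\B|u-h|\,d\nu\leq C_n\int_\B(1-|z|)\,\Delta u.
\end{equation}

Let $f$ be as in Theorem~\ref{T:Sharp}. After scaling and composing with an automorphism, we may assume that $|f|\leq1$ and $f(0)\neq0$. From now on, constants may depend on $f$. Let $g\in\Hol(\B)$ define the smaller divisor, and put $u=\log|g|$. For $a\in\B$, let $\delta_a=1-|a|$, and let $\Psi_a$ be the involutive automorphism which interchanges $0$ and $a$. Its real Jacobian is
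\[ J_a(z)=\frac{(1-|a|^2)^{n+1}}{|1-\ip za|^{2n+2}}. \]

\begin{lem}\label{L:Local}
For every $a\in\B$ there is a pluriharmonic function $h_a$ in $\B$ with
\[ \int_\B|u-h_a|J_a\,d\nu\leq C/\delta_a. \]
\end{lem}

\begin{proof}
Put $V=\log|f\circ\Psi_a|\leq0$. Lemma~\ref{L:Disk}(a), applied to $\log|f|$ on a complex line through $0$ and $a$, gives a point $b$ with $|b|\leq1/2$ and $V(b)\geq-C/\delta_a$. The Green function of $\B$ with pole at $b$ is at least $c(1-|z|)$. So the Riesz representation of $V$ gives $\int(1-|z|)\Delta V\leq C/\delta_a$. Since $0\leq\Delta(u\circ\Psi_a)\leq\Delta V$, it remains to apply \eqref{E:HS} to $u\circ\Psi_a$ and change variables.
\end{proof}

\subsection{Proof of Theorem~\ref{T:Sharp}}
Multiplying $g$ by a zero-free function, we may assume that $h_0=0$. Then $u$ and all $h_a$ are integrable. Define a pluriharmonic function by
\[ h(z)=\int_\B u(\zeta)\Big(2\Re\frac1{(1-\ip z\zeta)^{n+1}}-1\Big)d\nu(\zeta), \]
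and put $D_a=h-h_a$. We will show, by descending induction on $j=n+1,\dots,0$, that
\begin{equation}\label{E:Induction}
|\nabla^jD_a(a)|\leq C\delta_a^{-1-j},\quad a\in\B.
\end{equation}
The kernel above reproduces integrable pluriharmonic functions, so $D_a$ is the integral of $u-h_a$ against it. Its derivatives of order $n+1$ at $z=a$ are at most $C\delta_a^{-n-1}J_a(\zeta)$. Hence Lemma~\ref{L:Local} gives \eqref{E:Induction} for $j=n+1$.

If $|b-a|\leq\delta_a/2$, then $J_a$ and $J_b$ are comparable. So the harmonic function $(h_a-h_b)\circ\Psi_b$ has $L^1$-norm at most $C/\delta_a$. It follows that $|h_a-h_b|\leq C/\delta_a$ on a Euclidean ball of radius $c\delta_a$ around $b$, and therefore
\begin{equation}\label{E:Neighbours}
|\nabla^j(D_a-D_b)(b)|\leq C\delta_a^{-1-j},\quad 0\leq j\leq n+1.
\end{equation}

Assume that \eqref{E:Induction} holds for $j+1$. By \eqref{E:Neighbours}, we have $|\nabla^{j+1}D_a|\leq C\delta_a^{-2-j}$ on the ball $|b-a|\leq\delta_a/2$. Integrating along a segment, and using \eqref{E:Neighbours} again, we obtain
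\[ |\nabla^jD_b(b)|\leq|\nabla^jD_a(a)|+C\delta_a^{-1-j},\quad|b-a|\leq\delta_a/2. \]
Any point of $\B$ is reached from the origin by steps of this kind along a radius, in which every step but the last halves the distance to the boundary. Summing a geometric series, we get \eqref{E:Induction} for $j$.

Finally, the mean value inequality for $(u-h_a)\circ\Psi_a$ and Lemma~\ref{L:Local} show that $u(a)-h_a(a)\leq C/\delta_a$. Together with \eqref{E:Induction} for $j=0$, this gives $u(a)-h(a)\leq C/\delta_a$. If $E$ is holomorphic and $\Re E=h$, then $G=ge^{-E}$ has the required divisor and growth. \qed

\end{document}
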